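\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}

\begin{document}

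\title[Non-uniformity for $\fsl_n(\Z)$ and $\SL_n(\Z_p)$]{Subalgebra growth of $\fsl_n(\Z)$ and subgroup growth of $\SL_n(\Z_p)$ are not finitely uniform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The local factors of the subalgebra zeta function of $\fsl_2(\Z)$ at odd primes $p$ are given by a single rational function in $p$ and $p^{-s}$. We prove that for $\fsl_n(\Z)$, with $n$ sufficiently large, no finite list of rational functions suffices. In fact, the number of $\F_p$-points of any scheme of finite type over $\Z$ is a linear combination, with coefficients rational in $p$, of coefficients of these zeta functions. We prove the same for the numbers of open subgroups of $\SL_n(\Z_p)$ whose index is a given polynomial in $p$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Uniformity}
By a Lie ring we mean a Lie algebra $L$ over $\Z$ whose additive group is free of finite rank. Let $a_h(L)$ be the number of subalgebras of index $h$ in $L$. Grunewald, Segal, and Smith~\cite{GSS} introduced the subalgebra zeta function
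\[ \zeta_L(s) = \sum_{h \geq 1} a_h(L) h^{-s} = \prod_p \zeta_{L,p}(s), \qquad \zeta_{L,p}(s) = \sum_{e \geq 0} a_{p^e}(L) p^{-es}. \]
The factor $\zeta_{L,p}(s)$ enumerates the subalgebras of $L \otimes \Z_p$, and they proved that it is rational in $p^{-s}$. One calls $\zeta_L$ \emph{finitely uniform} if there are finitely many rational functions $W_j$ in two variables over $\Q$ such that every $\zeta_{L,p}(s)$ equals $W_j(p,p^{-s})$ for some $j$. It is \emph{uniform} if one function serves for almost all $p$.

The uniformity problem, which goes back to~\cite{GSS}, is to decide which zeta functions have these properties. By a theorem of du Sautoy and Grunewald~\cite{dSG}, the variation of $\zeta_{L,p}$ with $p$ is governed by the numbers of $\F_p$-points of finitely many varieties. These arise from a resolution of singularities and are seldom known. Du Sautoy~\cite{dSell} gave the first example that is not finitely uniform, by building an elliptic curve into the presentation of a nilpotent group.

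The split simple Lie rings have no parameters in which a curve could be placed, and the smallest of them behaves as well as possible. By work of Ilani, du Sautoy, and du Sautoy and Taylor~\cite{Ilani,dSsl2,dST}, for odd $p$ we have
\[ \zeta_{\fsl_2(\Z),p}(s) = \frac{1-p^{1-3s}}{(1-p^{-s})(1-p^{1-s})(1-p^{1-2s})(1-p^{2-2s})}. \]
To our knowledge, the uniformity problem for $\fsl_n(\Z)$ has been open for every $n \geq 3$. We settle it for all large $n$. Write $\N = \{1,2,\dots\}$, $\N_0 = \N \cup \{0\}$, and $[k] = \{1,\dots,k\}$.

\begin{thm} \label{thm:nonuniform}
For all sufficiently large $n$, the subalgebra zeta function of $\fsl_n(\Z)$ is not finitely uniform.
\end{thm}

This follows from a stronger statement: the point count of every variety can be recovered from these zeta functions.

\begin{thm} \label{thm:lie}
Let $Y$ be a scheme of finite type over $\Z$, and let $\mathcal{N} \subset \N$ be infinite. There exist $r \in \N$ and, for each $j \in [r]$, integers $n_j \in \mathcal{N}$ and $e_j \in \N_0$ and a rational function $W_j \in \Q(X)$, such that for almost all primes $p$ we have
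\[ |Y(\F_p)| = \sum_{j=1}^r W_j(p) \, a_{p^{e_j}}(\fsl_{n_j}(\Z)). \]
\end{thm}

\subsection{Counting subgroups}
The same phenomenon occurs for the groups $\SL_n(\Z_p)$, and here one value of $n$ suffices. Let $a_h(G)$ be the number of open subgroups of index $h$ in a profinite group $G$. As $\SL_n(\Z_p)$ is not a pro-$p$ group, we allow the index to be any polynomial in $p$. Call a function $f$ of the prime $p$ \emph{finitely uniform} if there are finitely many $W_j \in \Q(X)$ such that, for almost all $p$, the value $f(p)$ is one of the $W_j(p)$. Functions that are polynomial on residue classes are examples.

\begin{thm} \label{thm:group}
Let $Y$ be a scheme of finite type over $\Z$. For every sufficiently large $n$ there exist $N_1,\dots,N_r \in \Z[X]$ and $W_1,\dots,W_r \in \Q(X)$ such that for almost all primes $p$ we have
\[ |Y(\F_p)| = \sum_{j=1}^r W_j(p) \, a_{N_j(p)}(\SL_n(\Z_p)). \]
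In particular, for every sufficiently large $n$ there is a polynomial $N \in \Z[X]$ such that $p \mapsto a_{N(p)}(\SL_n(\Z_p))$ is not finitely uniform.
\end{thm}

\begin{rem}
We do not determine the least $n$ for which finite uniformity fails; in particular, the case of $\fsl_3(\Z)$ remains open. Our method does not apply to the principal congruence subgroups of $\SL_n(\Z_p)$.
\end{rem}

\subsection{Comparison with related zeta functions}
Two other natural families have recently been shown not to be uniform. Ray~\cite{Ray} proved that the number of unital subrings of index $p^{17}$ in $\Z^{10}$ is not a polynomial in $p$, by detecting the cusp form of weight twelve in it. He asks in~\cite[\S1.5]{Ray} about analogues for Lie rings. Du Sautoy and Lee~\cite{dSL} have announced that the number of normal subgroups of index $p^{13}$ in the free nilpotent group of class eight on two generators is not polynomial on residue classes.

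The difficulty in such problems is cancellation. It is not enough to find a family of subobjects parametrized by an interesting variety, since the other subobjects of the same index could restore a polynomial total. The papers just cited account for all contributions to one particular coefficient. We separate the contributions by letting $n$ vary.

A subalgebra of index $p^{O(n)}$ in $\fsl_n(\Z_p)$ contains a block $\fsl_{n-u}(\Z_p)$ with $u$ bounded, and is described by lattices in a complementary module of rank $u$. The count depends on $n$ only through $p^n$, and different values of $u$ contribute linearly independent polynomials in $p^n$. Sorting sublattices of an $m$-th direct power by their span in a single factor, so that $m$ enters only through explicit factors, is a technique of Bauer and Schein~\cite[Lemma~2.3 and Proposition~3.2]{BS}; our Lemma~\ref{lem:count} is a count of this kind. By iterating the separation we isolate subalgebras with any number of blocks in prescribed relative positions. Suitable positions encode configurations of points and lines in the plane.

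That such configurations model arbitrary equations is classical, and is the basis of Mn\"ev's theorem~\cite{Mnev}. Expressing universality as a spanning property for point counts is an idea of Belkale and Brosnan~\cite{BB}.

\subsection{Structure of the paper}
Section~\ref{sec:prelim} contains the auxiliary results. These concern plane configurations, the existence of a large block, the data that describe a subalgebra with several blocks, and the count of such data. In Section~\ref{sec:proofs} we rewrite the coefficients of $\zeta_{\fsl_n(\Z)}$ in terms of these data, relate the data to configurations, and prove the three theorems.

\section{Preliminaries} \label{sec:prelim}

\subsection{A universality result}
Let $\mathcal{F}$ be the set of $\Q$-valued functions on the primes, two functions being identified if they agree almost everywhere. It is a vector space over $\Q(X)$, where $W$ acts as multiplication by $W(p)$. The finitely uniform functions form a subspace. The following example is the one used in~\cite{dSell}.

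\begin{lem} \label{lem:elliptic}
Let $Y_0$ be the affine curve $y^2 = x^3 - x$. The function $p \mapsto |Y_0(\F_p)|$ is not finitely uniform.
\end{lem}
\begin{proof}
Put $\tau_p = p - |Y_0(\F_p)|$, so that $|\tau_p| \leq 2\sqrt{p}$. A rational function agreeing with $\tau_p$ infinitely often is bounded at infinity. Thus finite uniformity would make $\tau_p$ bounded. If $p \equiv 1 \bmod 4$, then $p - (\tau_p/2)^2$ is the square of an integer, by a theorem of Gauss. There would therefore be only $O(\sqrt{x})$ such primes up to $x$, whereas the sum of their reciprocals diverges.
\end{proof}

Let $\Gamma$ be a finite bipartite graph with vertex classes $I$ and $J$. A \emph{realization} of $\Gamma$ assigns a point of $\mathbb{P}^2(\F_p)$ to each $i \in I$ and a line to each $j \in J$, so that adjacent vertices receive incident objects. Coincidences and further incidences are allowed. Let $\rho_\Gamma(p)$ be the number of realizations.

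\begin{lem} \label{lem:staudt}
For every scheme $Y$ of finite type over $\Z$, the function $|Y(\F_p)|$ lies in the $\Q(X)$-span of the functions $\rho_\Gamma$.
\end{lem}
\begin{proof}
We use the constructions of von Staudt. After stratifying $Y$ and introducing extra variables, we may assume that $Y$ is affine and is defined by equations of the forms $t_a = 1$, $t_a + t_b = t_c$, and $t_a t_b = t_c$. By inclusion and exclusion, the span contains the number of configurations with any prescribed incidences and non-incidences.

Begin with four points and, for each pair of them, a line through that pair and not through the other two points. The group $\PGL_3(\F_p)$ acts simply transitively on such configurations. Normalize the points to be $(1:0:0)$, $(0:1:0)$, $(0:0:1)$, $(1:1:1)$, and write $(x,y)$ for $(x:y:1)$. For each variable, add a point $(t_a,0)$ lying on the $x$-axis and not on the line at infinity.

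The count is unchanged if we add the join of two points, or the meet of two lines, that are distinct in every configuration. In this way we obtain $(1,0)$, $(0,1)$, and the point at infinity of the line joining them. We can then draw the lines $x = \mathrm{const}$, $y = \mathrm{const}$, and $x+y = \mathrm{const}$ through any affine point already constructed. This yields the points $(0,t_a)$, $(t_a,t_b)$, and $(1,t_b)$. Each equation is now one incidence:
\begin{itemize}
\item $t_a = 1$ says that $(t_a,0)$ lies on the line $x = 1$;
\item $t_a + t_b = t_c$ says that $(t_a,t_b)$ lies on the line $x + y = t_c$;
\item $t_a t_b = t_c$ says that $(t_a,t_c)$ lies on the join of $(0,0)$ and $(1,t_b)$.
\end{itemize}
The number of configurations is $|\PGL_3(\F_p)| \cdot |Y(\F_p)|$.
\end{proof}

\subsection{Subalgebras of small index}
Given a decomposition $E = V \oplus U$ of a free module, we regard $\fsl(V)$ as a subalgebra of $\fsl(E)$ that annihilates $U$.

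\begin{pro} \label{pro:block}
Let $C \in \N$. If $n$ is large in terms of $C$, and $p$ is large in terms of $n$, then every subalgebra $\fs \leq \fsl_n(\Z_p)$ of index at most $p^{Cn}$ contains $\fsl(V)$ for some decomposition $\Z_p^n = V \oplus U$ with $\mathrm{rk}\, U \leq 2C$.
\end{pro}
\begin{proof}
First let $F$ be a field of characteristic zero, and let $\fs \leq \fsl_n(F)$ have codimension at most $Cn$. Let $m = n_1 \geq n_2 \geq \cdots$ be the dimensions of the composition factors of the $\fs$-module $F^n$. Since $\fs$ stabilizes a flag with these quotients,
\begin{equation} \label{equ:flag}
Cn \geq \sum_{i<j} n_i n_j = \frac12 \sum_i n_i(n-n_i) \geq \frac12 n (n-m).
\end{equation}
So $n - m \leq 2C$, and the image $\fs_1$ of $\fs$ on the largest factor has dimension $m^2 - O(m)$.

Over $\overline{F}$ this factor is a sum of $t$ irreducible modules of equal dimension. Then $\dim \fs_1 \leq m^2/t$, so $t = 1$. Hence $\fs_1$ is reductive with center consisting of scalars. A proper irreducible subalgebra of $\fsl_m(\overline{F})$ has dimension at most $m(m+1)/2$; see~\cite{Dynkin}. Therefore $[\fs_1,\fs_1] = \fsl_m(F)$. A Levi subalgebra of $\fs$ thus has an ideal that maps isomorphically onto $\fsl_m(F)$. Under this ideal $F^n$ splits as $V \oplus U$, where $V$ is the natural module and $U$ is trivial because $\dim U < m$. The ideal is $\fsl(V)$.

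For fixed $C$ and $n$, the statement just proved is a first-order sentence about $F$. By the compactness theorem it holds for $F = \F_p$ when $p$ is large.

Now let $\fs \leq \fsl_n(\Z_p)$ be as in the proposition. In a suitable basis, its reduction modulo $p$ contains the standard $\fsl_m(\F_p)$, with $m \geq n - 2C \geq 5$. As $p$ is large, we can choose non-zero $\lambda_1,\dots,\lambda_m \in \F_p$ with sum zero such that the differences $\lambda_a - \lambda_b$, for $a \neq b$, are distinct from each other, from $0$, and from all $\pm\lambda_c$. Let $x \in \fs$ lift $\mathrm{diag}(\lambda_1,\dots,\lambda_m,0,\dots,0)$. By Hensel's lemma, the eigenspace decomposition lifts to an $x$-stable decomposition
\[ \Z_p^n = \Z_p v_1 \oplus \cdots \oplus \Z_p v_m \oplus U. \]
Let $E_{ab}$, for distinct $a,b \in [m]$, be the corresponding matrix units. The eigenvalue $\lambda_a - \lambda_b$ of $\ad x$ modulo $p$ is simple, so the projection onto $\Z_p E_{ab}$ is a polynomial in $\ad x$ over $\Z_p$. Applying it to an element of $\fs$ congruent to $E_{ab}$ shows that $E_{ab} \in \fs$. These elements generate $\fsl(V)$, where $V = \bigoplus_a \Z_p v_a$.
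\end{proof}

\subsection{Block data}
Let $k \in \N_0$, and let $U$ be a free $\Z_p$-module of rank $u$ with dual $U^*$. We identify $\End(U)$ with $U \otimes U^*$ and write $e_1,\dots,e_k$ for the standard basis of $\Z_p^k$. Put
\[ \ft_k(U) = \{ (\tau,y) \in \Z_p^k \oplus \End(U) : \tau_1 + \cdots + \tau_k + \tr y = 0 \}. \]
This is a Lie algebra with bracket $[(\tau,y),(\tau',y')] = (0,[y,y'])$. It contains $\fsl(U)$, and it acts on $U$ and $U^*$ through $y$. The next definition is a variant of the nets of ideals used by Borevich and Vavilov~\cite{BV}.

\begin{dfn}
A \emph{$k$-predatum} $D$ on $U$ consists of integers $f_{ij} \in \N_0$ with $f_{ii} = 0$, finite-index submodules $A_i \leq U$ and $B_i \leq U^*$, and a finite-index subalgebra $\fh \leq \ft_k(U)$, such that for all $i,j,l \in [k]$:
\begin{itemize}
\item[(D1)] $f_{il} \leq f_{ij} + f_{jl}$, \ $p^{f_{ij}} A_i \leq A_j$, \ $p^{f_{ij}} B_j \leq B_i$, \ and $B_i(A_j) \subset p^{f_{ij}}\Z_p$;
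\item[(D2)] $A_i$ and $B_i$ are $\fh$-stable;
\item[(D3)] $\fh$ contains $(p^{f_{ij}+f_{ji}}(e_i - e_j), 0)$ and $(-\beta(\alpha)e_i, \alpha \otimes \beta)$ for all $\alpha \in A_i$ and $\beta \in B_i$.
\end{itemize}
It is a \emph{$k$-datum} if moreover
\begin{itemize}
\item[(D4)] $f_{ij} + f_{ji} \geq 1$ for $i \neq j$, and $B_i(A_i) \subset p\Z_p$ for all $i$.
\end{itemize}
Its \emph{type} is the triple $\theta = ((d_{ij}), (c_i), b)$ defined by
\[ d_{ij} = f_{ij} + f_{ji}, \qquad p^{c_i} = [U : A_i][U^* : B_i], \qquad p^b = [\ft_k(U) : \fh]. \]
Let $Z^k_u(\theta) \in \mathcal{F}$ be the number of $k$-data of type $\theta$ on $\Z_p^u$.
\end{dfn}

A $0$-datum is just a finite-index subalgebra of $\fsl(U)$, so $Z^0_n(b) = a_{p^b}(\fsl_n(\Z))$. Note that $c_i$ is the valuation of the determinant of the pairing $B_i \times A_i \to \Z_p$. In particular, (D4) implies $c_i \geq u$.

Let $V_1,\dots,V_k$ be free $\Z_p$-modules of ranks $m_1,\dots,m_k$, and put $\fl = \bigoplus_i \fsl(V_i)$. Let $\pi$ be the map on block diagonal endomorphisms of $V_1 \oplus \cdots \oplus V_k \oplus U$ that sends $(x_1,\dots,x_k,y)$ to $((\tr x_i)_i, y)$. For a $k$-predatum $D$, set
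\begin{equation} \label{equ:gD}
\fg(D) = \pi^{-1}(\fh) \oplus \bigoplus_{i \neq j} p^{f_{ij}} (V_i \otimes V_j^*) \oplus \bigoplus_i \big( (A_i \otimes V_i^*) \oplus (V_i \otimes B_i) \big).
\end{equation}

\begin{lem} \label{lem:dictionary}
Suppose that $3 \leq m_i < p$ for all $i$. Then $D \mapsto \fg(D)$ is a bijection from the $k$-predata on $U$ to the finite-index subalgebras of $\fsl(V_1 \oplus \cdots \oplus V_k \oplus U)$ that contain $\fl$.
\end{lem}
\begin{proof}
The ambient algebra is a direct sum of copies of the $\fl$-modules $\fsl(V_i)$, $V_i \otimes V_j^*$ for $i \neq j$, $V_i$, $V_i^*$, and $\Z_p$. Modulo $p$ these are absolutely irreducible and pairwise non-isomorphic. By the density theorem and Nakayama's lemma, the enveloping algebra of $\fl$ maps onto the product of their endomorphism rings. So every $\fl$-stable submodule of finite index containing $\fl$ has the form~\eqref{equ:gD}, for unique integers $f_{ij}$ and submodules $A_i$, $B_i$, $\fh$.

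It remains to express closure under the bracket. Brackets involving $\pi^{-1}(\fh)$ give (D2) and the condition that $\fh$ is a subalgebra. Brackets of two opposite off-diagonal blocks give (D3); for example,
\[ [\alpha \otimes \varphi, v \otimes \beta] = \varphi(v)\, \alpha \otimes \beta - \beta(\alpha)\, v \otimes \varphi. \]
The remaining brackets are products of blocks, up to sign, and give (D1).
\end{proof}

Let $V$ be free of rank $m$, with $3 \leq m < p$, and put $E = V \oplus U$. Apply Lemma~\ref{lem:dictionary} twice, regarding $V$ once as a block $V_{k+1}$ and once as a part of $E$. We obtain a bijection $D \mapsto \widehat{D}$ from the $(k+1)$-predata on $U$ to those $k$-predata on $E$ for which $\fsl(V) \leq \widehat{\fh}$. We call $\widehat{D}$ the \emph{inflation} of $D$. Writing $*$ for the index $k+1$, we have $\widehat{f}_{ij} = f_{ij}$ and
\[ \widehat{A}_i = p^{f_{*i}} V \oplus A_i, \qquad \widehat{B}_i = p^{f_{i*}} V^* \oplus B_i. \]
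The algebra $\widehat{\fh}$ is the sum of $A_* \otimes V^*$, of $V \otimes B_*$, and of the block diagonal elements that map into $\fh$ on taking the trace of the $V$-block. The types are therefore related by
\begin{equation} \label{equ:types}
\widehat{d}_{ij} = d_{ij}, \qquad \widehat{c}_i = m d_{i*} + c_i, \qquad \widehat{b} = m c_* + b.
\end{equation}
The formulae also show that $D$ is a datum if and only if $\widehat{D}$ is a datum and $B_*(A_*) \subset p\Z_p$.

\subsection{A counting lemma}
The group $\GL(E)$ acts on the $k$-data on $E$, preserving types. The next lemma shows that, once the position of $V$ is allowed to vary, its rank enters the count only through an explicit factor.

\begin{lem} \label{lem:count}
Suppose that $3 \leq m < p$ and $u < m$. Let $\mathcal{D}$ be a finite $\GL(U)$-stable set of $(k+1)$-data on $U$, all with $c_* = \kappa$. Let $\widehat{\mathcal{D}}$ be the set of $\GL(E)$-translates of their inflations. Then
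\[ |\widehat{\mathcal{D}}| = \binom{m+u}{u}_{\!p} \, p^{m(\kappa-u)} \, |\mathcal{D}|, \]
where $\binom{m+u}{u}_p$ is the Gaussian binomial coefficient.
\end{lem}
\begin{proof}
A \emph{splitting} is a decomposition $E = V' \oplus U'$ with $\mathrm{rk}\, V' = m$. It is the same thing as a perfectly paired couple of rank $m$ summands $V' \leq E$ and $V'^* \leq E^*$. Give the two Grassmannians their $\GL(E)$-invariant measures, normalized so that the charts $\Hom(V,U)$ and $\Hom(V^*,U^*)$ have measure one. Each Grassmannian then has measure $\binom{m+u}{u}_p p^{-mu}$. So does the set of splittings, since for fixed $V'$ the possible $V'^*$ form a chart.

Call a splitting \emph{good} for $\widehat{D} \in \widehat{\mathcal{D}}$ if $\fsl(V') \leq \widehat{\fh}$. We determine the good splittings when $\widehat{D}$ is the inflation of $D \in \mathcal{D}$. The lattices
\[ M = V \oplus A_* \leq E, \qquad M' = V^* \oplus B_* \leq E^* \]
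are $\widehat{\fh}$-stable. For a good splitting, $V' \cap M$ is $\fsl(V')$-stable, so it equals $p^j V'$ for some $j$. The group $V'/p^jV'$ embeds in $E/M$, which has $u < m$ generators. Hence $j = 0$ and $V' \leq M$. Likewise $V'^* \leq M'$.

Let $\mathcal{S}$ be the set of splittings with $V' \leq M$ and $V'^* \leq M'$. Since $B_*(A_*) \subset p\Z_p$, the pairing of $M$ with $M'$ factors modulo $p$ through the projections to $V$ and $V^*$. So the members of $\mathcal{S}$ are precisely the couples formed by the graphs of an element of $\Hom(V,A_*)$ and an element of $\Hom(V^*,B_*)$. Thus $\mathcal{S}$ has measure $p^{-m\kappa}$.

If $x$ lies in $A_* \otimes V^*$ or in $V \otimes B_*$, then $x \in \widehat{\fh}$ and $x^2 = 0$. Conjugation by $1+x$ is $1 + \ad x + \frac12 (\ad x)^2$, so $1+x$ fixes $\widehat{D}$. It also preserves $M$ and $M'$. Given a member of $\mathcal{S}$, an element of the first kind moves $V'$ to $V$. An element of the second kind then moves $V'^*$ to $V^*$ while fixing $V$. Hence the good splittings are exactly the members of $\mathcal{S}$, and the stabilizer of $\widehat{D}$ permutes them transitively.

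Now $\GL(V)$ fixes every inflation, and $\mathcal{D}$ is $\GL(U)$-stable. By transitivity, the members of $\widehat{\mathcal{D}}$ for which $V \oplus U$ is good are exactly the inflations of members of $\mathcal{D}$. So every splitting is good for exactly $|\mathcal{D}|$ members of $\widehat{\mathcal{D}}$. Integrating over the splittings gives
\[ |\widehat{\mathcal{D}}| \, p^{-m\kappa} = \binom{m+u}{u}_{\!p} \, p^{-mu} \, |\mathcal{D}|. \qedhere \]
\end{proof}

\section{Zeta functions, block data, and configurations} \label{sec:proofs}

\subsection{Rewriting the coefficients}
Fix $k, \kappa \in \N_0$, an integer $\varepsilon$, and, for $i \in [k]$, integers $\delta_i \geq 1$ and $\gamma_i$. Fix also integers $d_{ij} = d_{ji} \geq 1$ for distinct $i,j \in [k]$. Using these $d_{ij}$, define a type $\widehat{\theta}_n$ of $k$-data and a type $\theta_u$ of $(k+1)$-data by
\begin{align*}
\widehat{\theta}_n &: \quad \widehat{c}_i = n\delta_i + \gamma_i, \quad \widehat{b} = n\kappa + \varepsilon; \\
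\theta_u &: \quad c_i = u\delta_i + \gamma_i, \quad b = u\kappa + \varepsilon, \quad d_{i*} = \delta_i, \quad c_* = \kappa.
\end{align*}
By~\eqref{equ:types}, a datum of type $\theta_u$ in rank $u$ inflates to a datum of type $\widehat{\theta}_n$ in rank $n$. The converse holds for large $n$.

\begin{lem} \label{lem:type}
Let $u_0 \in \N_0$, let $n$ be large in terms of $u_0$ and the parameters above, and let $p > n$. If $D$ is a $(k+1)$-datum in rank $u \leq u_0$ whose inflation to rank $n$ has type $\widehat{\theta}_n$, then $D$ has type $\theta_u$.
\end{lem}
\begin{proof}
The type of $D$ satisfies
\[ (n-u) d_{i*} + c_i = n\delta_i + \gamma_i, \qquad (n-u) c_* + b = n\kappa + \varepsilon. \]
Since $c_i, b \geq 0$ and $n$ is large, we have $d_{i*} \leq \delta_i$ and $c_* \leq \kappa$. By (D1) we have $c_i \leq c_* + u d_{i*}$. The module $\ft_{k+1}(U)$ is spanned by the elements $(e_i - e_*,0)$ and $(-(\tr y) e_*, y)$, so (D3) gives $b \leq \sum_i d_{i*} + u c_*$. Thus $c_i$ and $b$ are bounded independently of $n$. For large $n$ this forces $d_{i*} = \delta_i$ and $c_* = \kappa$, and the values of $c_i$ and $b$ follow.
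\end{proof}

\begin{pro} \label{pro:rewrite}
For all sufficiently large $n$, the following equality holds in $\mathcal{F}$:
\[ Z^k_n(\widehat{\theta}_n) = \sum_{u=0}^{\kappa} \binom{n}{u}_{\!p} \, p^{(n-u)(\kappa-u)} \, Z^{k+1}_u(\theta_u). \]
\end{pro}
\begin{proof}
Let $\widehat{D}$ be a $k$-datum of type $\widehat{\theta}_n$ on $E = \Z_p^n$, with $p$ large in terms of $n$. Apply Proposition~\ref{pro:block}, with $C = \kappa+1$, to $\widehat{\fh} \cap \fsl(E)$. Choose a decomposition $E = V \oplus U$ with $\fsl(V) \leq \widehat{\fh}$ and $u = \mathrm{rk}\, U$ minimal. Then $u \leq 2\kappa+2$, and $\widehat{D}$ is the inflation of a predatum $D$.

Suppose that $\beta(\alpha) = 1$ for some $\alpha \in A_*$ and $\beta \in B_*$. Then $U = \Z_p\alpha \oplus \ker\beta$, and $\alpha \otimes V^*$ and $V \otimes \beta$ generate $\fsl(V \oplus \Z_p\alpha)$. This contradicts minimality. Hence $D$ is a datum. By Lemma~\ref{lem:type} it has type $\theta_u$, and so $u \leq c_* = \kappa$.

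Whenever $\widehat{D}$ is the inflation of a datum, the images of $A_*$ and $V \oplus A_*$ in $E/pE$ are $\widehat{\fh}$-stable. So $E/pE$ has a composition factor of dimension $n-u > n/2$, which shows that $\widehat{D}$ arises from only one $u \leq \kappa$. It remains to apply Lemma~\ref{lem:count}, for each $u \leq \kappa$, to the set of all data of type $\theta_u$.
\end{proof}

\begin{rem}
For $k = 0$, $\kappa = 1$, and $\varepsilon = -1$, the proposition gives $a_{p^{n-1}}(\fsl_n(\Z)) = 2\binom{n}{1}_p$. The subalgebras in question are the stabilizers of the lines and hyperplanes of $\F_p^n$.
\end{rem}

\begin{cor} \label{cor:span}
Let $\mathcal{N} \subset \N$ be infinite. For all $k \geq 1$, all $u$, and all types $\theta$, the function $Z^k_u(\theta)$ lies in the $\Q(X)$-span of the functions $a_{p^e}(\fsl_n(\Z))$ with $n \in \mathcal{N}$ and $e \in \N_0$.
\end{cor}
\begin{proof}
The coefficient of $Z_u^{k+1}(\theta_u)$ in Proposition~\ref{pro:rewrite} is $\phi_u(p,p^n)$, where
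\[ \phi_u(X,T) = X^{-u(\kappa-u)} \, T^{\kappa-u} \prod_{j=0}^{u-1} \frac{1 - X^{-j}T}{1 - X^{j+1}}. \]
As polynomials in $T$, the $\phi_u$ have degree $\kappa$ and distinct orders of vanishing at $T = 0$. They therefore form a basis of the polynomials of degree at most $\kappa$ over $\Q(X)$. For distinct $n_0,\dots,n_\kappa$ the matrix $(\phi_u(X,X^{n_j}))$ is thus invertible.

Taking large $n_j \in \mathcal{N}$, we express each $Z^{k+1}_u(\theta_u)$ with $u \leq \kappa$ as a combination of the functions $Z^k_{n_j}(\widehat{\theta}_{n_j})$. Every non-zero function $Z^{k+1}_u(\theta)$ is of this form for suitable parameters. The claim follows by induction, beginning with the passage from $0$-data to $1$-data.
\end{proof}

\subsection{Restatement in terms of configurations}
Let $\Gamma$ be a bipartite graph with vertex classes $I$ and $J$, and let $r \in \N$. Put
\[ P = \{\infty\} \cup \big( (I \cup J) \times [r] \big). \]
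Set $w_i = 1$ on $I \times [r]$, $w_i = 2$ on $J \times [r]$, and $w_\infty = 3$. Two distinct elements $(v,a)$ and $(v',a')$ are \emph{related} if $v = v'$ or $v$ is adjacent to $v'$. The element $\infty$ is related to nothing.

We consider data on $U = \Z_p^3$ indexed by $\{0\} \cup P$, so that $k = |P| + 1$. Let $\theta(\Gamma,r)$ be the type given, for distinct $i,j \in P$, by
\[ d_{0i} = 1, \quad d_{ij} = \begin{cases} 1 & \text{if $i,j$ are related,} \\ 2 & \text{otherwise,} \end{cases} \quad c_0 = 3, \quad c_i = 6 - w_i, \quad b = |P| + 9. \]
Write $Z(\Gamma,r) = Z^k_3(\theta(\Gamma,r))$.

\begin{pro} \label{pro:config}
The function $(2p^2+2p+5)\rho_\Gamma(p)$ is a $\Q$-linear combination of the functions $Z(\Gamma,r)$ with $r \in \N$.
\end{pro}
\begin{proof}
Consider a datum of type $\theta(\Gamma,r)$. Put $L = A_0$, and let $L^* \subset U^* \otimes \Q_p$ be the dual lattice. By (D4) we have $B_0 \leq pL^*$, and $c_0 = 3$ forces equality. The condition $B_0 \leq U^*$ then says that $pU \leq L \leq U$. By (D3), the algebra $\fh$ contains $p\,\ft_k(L)$, which has index $p^{|P|+9}$ in $\ft_k(U)$. Hence
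\begin{equation} \label{equ:h}
\fh = p\,\ft_k(L).
\end{equation}

Put $t_i = f_{i0} \in \{0,1\}$, and rescale by setting
\[ f'_{ij} = f_{ij} - t_i + t_j, \qquad A'_i = p^{t_i} A_i, \qquad B'_i = p^{-t_i} B_i. \]
Conditions (D1)--(D4) keep their form, and now $f'_{i0} = 0$ and $f'_{0i} = 1$ for $i \in P$. The instances of (D1) that involve the index $0$ say precisely that, for $i,j \in P$,
\[ f'_{ij} \in \{0,1\}, \qquad pL \leq A'_i \leq L, \qquad pL^* \leq B'_i \leq L^*. \]
In view of~\eqref{equ:h}, condition (D2) is then automatic. Put $\overline{L} = L/pL$, and consider the subspaces $\overline{A}_i = A'_i/pL \leq \overline{L}$ and $\overline{B}_i = B'_i/pL^* \leq \overline{L}^*$. For distinct $i,j \in P$, write $i \prec j$ if $f'_{ij} = 0$. The remaining axioms and the prescribed type amount to the following conditions.
\begin{enumerate}
\item The relation $\prec$ is a partial order whose comparable pairs are the related pairs.
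\item If $i \prec j$, then $\overline{A}_i \leq \overline{A}_j$ and $\overline{B}_j \leq \overline{B}_i$. Otherwise $\overline{B}_i$ annihilates $\overline{A}_j$.
\item We have $\dim \overline{A}_i + \dim \overline{B}_i = w_i$, and one of the two spaces is zero.
\end{enumerate}
The last clause comes from (D3) and~\eqref{equ:h}. Taking $i = \infty$ in (3) and using (2), we see that either all $\overline{B}_i$ vanish or all $\overline{A}_i$ vanish.

To undo the rescaling we need $f_{ij} \geq 0$, $A_i \leq U$, and $B_i \leq U^*$. Put $S = \{ i \in P : t_i = 1 \}$ and $Q = pU/pL \leq \overline{L}$. These requirements become:
\begin{enumerate}
\setcounter{enumi}{3}
\item The set $S$ is downward closed, $\overline{A}_i \leq Q$ for $i \in S$, and $\overline{B}_i \leq Q^\perp$ for $i \notin S$.
\end{enumerate}
The number of lattices $L$ with $\dim Q = j$ is $\binom{3}{j}_p$, the number of $j$-dimensional subspaces of $\F_p^3$. For the purpose of counting we may therefore fix $\overline{L} = \F_p^3$ and let $Q$ run over its subspaces. The two alternatives above are exchanged by passing to the dual space, reversing $\prec$, and complementing $S$. So $Z(\Gamma,r)$ is twice the number of solutions with all $\overline{B}_i = 0$.

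In such a solution $\dim \overline{A}_i = w_i$. By (2), related elements with $w_i < w_j$ satisfy $i \prec j$. The order is thus given by an arbitrary linear order on each fiber $\{v\} \times [r]$. The spaces $\overline{A}_i$ are constant on fibers, and they form an arbitrary realization of $\Gamma$.

Order $\{\infty\} \cup I \cup J$ by placing each vertex of $I$ below its neighbors. The image $T$ of $S$ in this set is downward closed. The set $S$ contains the whole fiber over each non-maximal element of $T$. Over each maximal element other than $\infty$, it contains any one of the $r$ non-empty initial segments. Let $\mu(T)$ be the number of these maximal elements. Then
\[ Z(\Gamma,r) = 2 \, (r!)^{|I|+|J|} \sum_T r^{\mu(T)} \nu_T(p), \]
where $\nu_T(p)$ counts realizations of $\Gamma$ together with a subspace $Q$ containing the spaces indexed by $T$, the space indexed by $\infty$ being $\F_p^3$.

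The sum is a polynomial in $r$ of degree at most $|I|+|J|$, so its constant term is a rational linear combination of its values. That term comes from $T = \emptyset$ and $T = \{\infty\}$, for which there are respectively $2p^2+2p+4$ choices and one choice of $Q$. It equals $(2p^2+2p+5)\rho_\Gamma(p)$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:nonuniform} and~\ref{thm:lie}}
Theorem~\ref{thm:lie} follows by combining Lemma~\ref{lem:staudt}, Proposition~\ref{pro:config}, and Corollary~\ref{cor:span}.

Let $\mathcal{N}$ be the set of $n$ for which $\zeta_{\fsl_n(\Z)}$ is finitely uniform. For $n \in \mathcal{N}$, expanding the finitely many rational functions in powers of $p^{-s}$ shows that each function $a_{p^e}(\fsl_n(\Z))$ is finitely uniform. If $\mathcal{N}$ were infinite, Theorem~\ref{thm:lie} for the curve $Y_0$ would contradict Lemma~\ref{lem:elliptic}. This proves Theorem~\ref{thm:nonuniform}. \qed

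\subsection{Proof of Theorem~\ref{thm:group}}
For groups there is no need to vary $n$, because the part of the index prime to $p$ already records the sizes of the blocks. Write $|\Delta|_{p'}$ for the part of the order of a finite group $\Delta$ that is prime to $p$. We use three known results.

\begin{itemize}
\item[(G1)] If $m$ is large and $p$ is large in terms of $m$, then an irreducible subgroup $\Delta \leq \GL_m(\F_p)$ not containing $\SL_m(\F_p)$ satisfies $|\Delta|_{p'} \leq p^{m^2/3}$. Indeed, by Liebeck~\cite{Liebeck}, either $|\Delta| \leq p^{3m+1}$ or $\Delta$ lies in an irreducible member of one of Aschbacher's geometric classes~\cite{Aschbacher}. The orders of those groups have $p'$-part at most $p^{m^2/4 + O(m)}$.
\item[(G2)] For $p \geq 5$, no proper closed subgroup of $\SL_2(\Z_p)$ maps onto $\SL_2(\F_p)$ \cite[IV.3.4]{Serre}.
\item[(G3)] Let $p > n^2$. Let $\mathfrak{i} \leq \fsl_n(\Z_p)$ consist of the matrices that are strictly upper triangular modulo $p$. The exponential is a measure-preserving bijection from $\mathfrak{i}$ onto a Sylow pro-$p$ subgroup of $\SL_n(\Z_p)$, under which finite-index subalgebras correspond to open subgroups~\cite{Lazard,GSK}.
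\end{itemize}

Fix $\theta = \theta(\Gamma,r)$, and relabel its index set as $[k]$. Choose ranks $m_k, m_{k-1}, \dots, m_1$ in this order, each sufficiently large in terms of $\theta$ and the earlier choices. Put $n = m_1 + \cdots + m_k + 3$. Since $m_1$ is chosen last, every sufficiently large $n$ arises. Define
\[ e = \sum_{i<j} d_{ij} m_i m_j + \sum_i c_i m_i + b, \qquad \eta(X) = \frac{\prod_{j=2}^n (1 - X^{-j})}{\prod_{i=1}^k \prod_{j=2}^{m_i} (1 - X^{-j})}, \]
and let $N(X) = X^e \eta(X)$. The function $\eta$ is an integer polynomial in $X^{-1}$ of degree $\sum_{i<j} m_i m_j + 3\sum_i m_i + k + 5 \leq e$. Hence $N \in \Z[X]$. From now on $p$ is large in terms of $n$.

\begin{lem} \label{lem:levi}
Let $H \leq \SL_n(\Z_p)$ be open of index $N(p)$. There is a decomposition $\Z_p^n = V_1 \oplus \cdots \oplus V_k \oplus U$, with $\mathrm{rk}\, V_i = m_i$, such that $H$ contains $\Lambda = \prod_i \SL(V_i)$. The composition factors of the $H$-module $\F_p^n$ have dimensions $m_1,\dots,m_k,1,1,1$. The kernel $R$ of the action on them is a pro-$p$ group with $H = R\Lambda$ and $H/R \cong \prod_i \SL_{m_i}(\F_p)$.
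\end{lem}
\begin{proof}
Let $\overline{V}_1, \overline{V}_2, \dots$ be the composition factors, of dimensions $n_1 \geq n_2 \geq \cdots$. Let $\Delta_i$ be the image of $H$ in $\prod_{j \geq i} \GL(\overline{V}_j)$, so that $\Delta_1 = H/R$. The group $R$ is pro-$p$, and the choice of $N$ gives
\begin{equation} \label{equ:order}
|\Delta_1|_{p'} = \prod_{i=1}^k |\SL_{m_i}(\F_p)|_{p'}.
\end{equation}

Put $\sigma(m) = m(m+1)/2$. Then $\log_p |\Delta_1|_{p'} = \sigma(m_1) + O(1)$, where implied constants may depend on $k$ and $n - m_1$, but not on $m_1$. On the other hand,
\[ \log_p |\Delta_1|_{p'} \leq \sum_j \sigma(n_j) = \sigma(n) - \sum_{j<l} n_j n_l. \]
As in~\eqref{equ:flag}, it follows that $n - n_1 = O(1)$. Hence $|\Delta_2| = p^{O(1)}$, and by (G1) the image of $H$ in $\GL(\overline{V}_1)$ contains $\SL(\overline{V}_1)$. Comparing orders again gives $\sigma(n_1) = \sigma(m_1) + O(1)$, so $n_1 = m_1$.

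The kernel of $\Delta_1 \to \Delta_2$ is normalized by $\SL(\overline{V}_1)$ and is too large to consist of scalars. It therefore lies between $\SL(\overline{V}_1)$ and $\GL(\overline{V}_1)$. Consequently $\log_p |\Delta_2|_{p'} = \sum_{i \geq 2} \sigma(m_i) + O(k)$, with an absolute implied constant, and we can repeat the argument. We find that $n_i = m_i$ and $\SL(\overline{V}_i) \leq \Delta_i$ for all $i \in [k]$.

Taking derived subgroups of preimages, for $i = k, \dots, 1$ in turn, shows that $\Delta_1$ contains $\prod_{i \leq k} \SL(\overline{V}_i)$. By~\eqref{equ:order} the quotient is a $p$-group. So the determinants on the $\overline{V}_i$ are trivial, as are the remaining composition factors. Thus $\Delta_1 = \prod_{i \leq k} \SL(\overline{V}_i)$.

By the Schur--Zassenhaus theorem, the diagonal torus of $\Delta_1$ lifts isomorphically to a subgroup $T \leq H$. As $T$ is abelian of exponent $p-1$, it is diagonalizable over $\Z_p$. Its characters on $\Z_p^n$ are the distinct coordinate characters of the blocks, together with the trivial character three times. This defines the modules $V_i$, each with an eigenbasis, and the fixed module $U$.

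Let $v, v'$ be two basis vectors of one $V_i$, and let $T' \leq T$ be the subgroup on which their characters agree. The eigenspaces of $T'$ are $\langle v,v' \rangle$, the other coordinate lines, and $U$. Since $|T'|$ is prime to $p$, the centralizer of $T'$ in $H$ maps onto its centralizer in $\Delta_1$. Let $K$ be the preimage, in the former centralizer, of the copy of $\SL_2(\F_p)$ belonging to $v$ and $v'$.

The group $K$ preserves the eigenspaces of $T'$. It acts on $\langle v,v' \rangle$ modulo $p$ as $\SL_2(\F_p)$, and on the other eigenspaces through pro-$p$ groups. The intersection of its closed derived series therefore lies in $\SL(\langle v,v' \rangle)$ and still maps onto $\SL_2(\F_p)$. By (G2) it equals $\SL(\langle v,v' \rangle)$. These subgroups generate $\Lambda$, which thus lies in $H$ and maps onto $\Delta_1$.
\end{proof}

\begin{pro} \label{pro:group}
There is a non-zero $\Phi \in \Q(X)$ such that $a_{N(p)}(\SL_n(\Z_p)) = \Phi(p) \, Z(\Gamma,r)$ in $\mathcal{F}$.
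\end{pro}
\begin{proof}
Let $\mathcal{G}$ be the set of $\GL_n(\Z_p)$-conjugates of the algebras $\fg(D)$, where $D$ has type $\theta$ and the blocks have ranks $m_i$. Applying Lemma~\ref{lem:count} $k$ times gives $|\mathcal{G}| = \Phi(p) Z(\Gamma,r)$, where $\Phi$ is a product of Gaussian binomial coefficients and a power of $X$. We construct a bijection onto $\mathcal{G}$ from the set of open subgroups of index $N(p)$.

Let $H$ be such a subgroup, with $R$ and $\Lambda$ as in Lemma~\ref{lem:levi}, and let $\fl = \bigoplus_i \fsl(V_i)$. By (G3), $\fr = \log R$ is a subalgebra. It acts as zero on the composition factors of $\F_p^n$. It is stable under $\Lambda$, and hence under $\fl$, since $2 \ad E_{ab}$ is the difference of the conjugations by $1 + E_{ab}$ and $1 - E_{ab}$. Moreover $\fr \cap \fl = p\fl$. So $\fg = \fr + \fl$ is a subalgebra, and comparing measures by (G3) gives
\begin{equation} \label{equ:index}
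[\SL_n(\Z_p) : H] = \eta(p) \, [\fsl_n(\Z_p) : \fg].
\end{equation}
Thus $\fg$ has index $p^e$.

By Lemma~\ref{lem:dictionary}, $\fg = \fg(D)$ for a predatum $D$. If (D4) failed, then $\fg$ would contain $\fsl(V')$ for a summand $V'$ properly containing some $V_i$. This is impossible, because $\fg$ preserves a composition series for $H$, in which $V_i/pV_i$ is an entire factor. So $D$ is a datum. Its $k$-fold inflation has the same type as the $k$-fold inflation of a datum of type $\theta$. By the choice of the $m_i$, we may apply Lemma~\ref{lem:type} $k$ times and conclude that $D$ has type $\theta$. Hence $\fg \in \mathcal{G}$.

Let $\fu \leq \fl$ consist of the strictly upper triangular elements. Then $\Sigma = R \exp(\fu)$ is a Sylow pro-$p$ subgroup of $H$. We have $\log \Sigma = \fr + \fu$, since the left side contains the right and both contain $\fr$ with the same index. All Sylow pro-$p$ subgroups of $H$ are $\Lambda$-conjugate to $\Sigma$. So $\fg$ is the span of their logarithms, and it depends only on $H$.

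Conversely, the elements of $\fg$ that are nilpotent modulo $p$ form the union of the $\Lambda$-conjugates of $\fr + \fu$, and their exponentials generate $H$. Thus $H \mapsto \fg$ is injective.

Finally, let $D$ be any datum of type $\theta$. In the notation of the proof of Proposition~\ref{pro:config}, the algebra $\fg(D)$ preserves the lattice $\bigoplus_i p^{t_i} V_i \oplus L$. Since $\prec$ is a partial order and all $\overline{A}_i$ or all $\overline{B}_i$ vanish, its action on this lattice modulo $p$ is block triangular for some ordering of the summands. By~\eqref{equ:h}, the diagonal block on $\overline{L}$ is zero and the other diagonal blocks have trace zero.

Let $\fr$ be the ideal on which all these diagonal blocks vanish. Then $\fg(D) = \fr + \fl$ and $\fr \cap \fl = p\fl$. Long products of elements of $\fr$ tend to zero, so $\fr$ lies in a conjugate of $\mathfrak{i}$. By (G3), $R = \exp \fr$ is an open pro-$p$ subgroup of $\SL_n(\Z_p)$. It is normalized by $\Lambda$ and meets $\Lambda$ in the kernel of reduction modulo $p$. The group $H = R\Lambda$ therefore satisfies~\eqref{equ:index}. It has index $N(p)$ and maps to $\fg(D)$.
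\end{proof}

By Lemma~\ref{lem:staudt} and Proposition~\ref{pro:config}, the function $|Y(\F_p)|$ is a $\Q(X)$-linear combination of finitely many functions $Z(\Gamma,r)$. Proposition~\ref{pro:group} applies to all of them with the same $n$, provided that $n$ is large. This proves the first assertion of Theorem~\ref{thm:group}. The second follows on taking $Y = Y_0$ and applying Lemma~\ref{lem:elliptic}. \qed

\end{document}
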